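\documentclass[12pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cC}{\mathcal C}
\newcommand{\bh}{\mathbf h}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\hk}[1]{|\!|\!|#1|\!|\!|}

\title{\bfseries Pointwise convergence of multiple ergodic averages for flows
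along polynomials and Hardy field functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that for every measure preserving flow, all real polynomials
$p_1,\dots,p_\ell$ and all bounded $h_1,\dots,h_\ell$, the averages
$\frac1N\int_0^Nh_1(T^{p_1(t)}x)\cdots h_\ell(T^{p_\ell(t)}x)\,dt$ converge
almost everywhere. This settles the continuous-time form of the
Furstenberg--Bergelson--Leibman conjecture for a single flow. The polynomials
may be replaced by functions from a Hardy field with arbitrary linear
dependencies, and iterates that are not proportional may act through different
commuting flows. We also identify the limit. The proof rests on a decoupling
theorem, which removes non-proportional iterates outside a set of polynomially
small measure. In discrete time we obtain a pointwise version of a theorem of
Bergelson and Reilly for functions of at most linear growth.
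\end{abstract}

\section{Introduction}

Furstenberg's proof of Szemer\'edi's theorem made averages of the form
\begin{equation}\label{eq:disc}
\frac1N\sum_{n=1}^Nh_1(T^{a_1(n)}x)\cdots h_\ell(T^{a_\ell(n)}x)
\end{equation}
a basic object of ergodic theory. They converge in norm for linear iterates
\cite{HK}, for polynomial iterates \cite{Walsh}, and for large classes of
functions from a Hardy field \cite{BMR,BR}. Much less is known about
convergence almost everywhere, which is what one needs in order to say anything
about an individual orbit. This paper treats the pointwise problem in
continuous time.

A \emph{Hardy field} $\mathcal H$ is a field of germs at $+\infty$ of smooth
real functions which is closed under differentiation. We write $f\prec g$ if
$f/g\to0$ and $f\preceq g$ if $f/g$ is bounded, and we call $f$
\emph{subpolynomial} if $f\preceq t^d$ for some $d$. We use the following
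standard facts.
\begin{itemize}
\item Elements of $\mathcal H$ are eventually monotone, so L'H\^opital's rule
applies to them.
\item If $t^{-d}\preceq f\preceq t^d$, then the \emph{index}
$\alpha=\lim tf'(t)/f(t)$ exists, $|f(t)|=t^{\alpha+o(1)}$, and
$f(ct)/f(t)\to c^\alpha$. If $|f|$ tends to $0$ or $\infty$, then $f'$ has
index $\alpha-1$.
\item If $g\in\mathcal H$ tends to $\infty$, then the germs $f\circ g^{-1}$,
$f\in\mathcal H$, form a Hardy field.
\end{itemize}
Our starting point is the following theorem. In it $[\cdot]$ is rounding to
the nearest integer and
$\E^W_{n\le N}x_n=W(N)^{-1}\sum_{n\le N}(W(n)-W(n-1))x_n$.

\begin{theorem}[Bergelson--Reilly {\cite[Theorem A(i)]{BR}}]\label{thm:BR}
Let $f_1,\dots,f_\ell\in\mathcal H$ be subpolynomial. Let $W\in\mathcal H$
satisfy $1\prec\log W\prec t$ and be compatible, in the sense of \cite{BR},
with every linear combination of the $f_i$. Then for every invertible measure
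preserving system and all bounded $h_i$, the averages
$\E^W_{n\le N}\prod_iT^{[f_i(n)]}h_i$ converge in $L^2$.
\end{theorem}

For polynomial iterates, almost everywhere convergence of \eqref{eq:disc} is
part of the Furstenberg--Bergelson--Leibman conjecture (see
\cite[Section 5.5]{BL} and \cite{Mirek}). For linear iterates it was proved by
Bourgain \cite{Bou} when $\ell=2$, by Huang, Shao and Ye \cite{HSY} for distal
systems, and recently by OpenAI \cite{OAI} when $\ell=3$ or $T$ is mixing.
Polynomials of distinct degrees are treated in \cite{KMT,KMPWW}. For flows,
norm convergence along polynomials is due to Potts \cite{Potts} and Austin
\cite{Austin}. Pointwise convergence for flows was obtained for $(t,t^2)$ in
\cite{CDKR}, for Hardy functions of well separated growth in \cite{Fr}, and for
some further families in \cite{HSX}. Our main result needs no separation and
no independence.

\begin{definition}
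Functions $f_1,\dots,f_\ell\in\mathcal H$ are \emph{admissible} if they are
subpolynomial and unbounded, and for some $\epsilon>0$ every real linear
combination $f$ of them is either bounded or satisfies $f\succ t^\epsilon$.
\end{definition}

For an admissible family we fix positive functions $g_1\succ\dots\succ g_m$
forming a basis of its span modulo bounded functions. With
$\mathbf g=(g_1,\dots,g_m)$ we then have
\[
f_i(t)=L_i(\mathbf g(t))+\theta_i+o(1)
\]
for nonzero linear forms $L_i$ on $\R^m$ and constants $\theta_i$. Flows are
jointly measurable and preserve the measure of a standard probability space
$(X,\mu)$.

\begin{maintheorem}\label{thm:A}
Let $f_1,\dots,f_\ell$ be admissible. Let $T_1,\dots,T_\ell$ be commuting flows
with $T_i=T_j$ whenever $L_i$ and $L_j$ are proportional. Then for all
$h_1,\dots,h_\ell\in L^\infty(\mu)$ the limit
\[
\lim_{N\to\infty}\frac1N\int_0^N\prod_{i=1}^\ell h_i\big(T_i^{f_i(t)}x\big)\,dt
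\]
exists for almost every $x$. It equals the $L^2$-limit, as $V\to\infty$, of
\begin{equation}\label{eq:model}
V^{-m}\int_{[0,V]^m}\prod_{i=1}^\ell T_i^{L_i(v)+\theta_i}h_i\,dv .
\end{equation}
\end{maintheorem}

\begin{example}
For a single flow the condition on the $T_i$ is empty, and every family of
nonconstant real polynomials is admissible. Thus Theorem \ref{thm:A} covers
$(t,2t,t^2)$ and $(t^2,\,2t^2,\,t^2+t,\,2t^2+2t)$. It also covers
$(t^{3/2},\,\sqrt2\,t^{3/2},\,t^{3/2}+t^{1/2},\,t\log t)$.
\end{example}

The proof has two independent parts. The first, Theorem \ref{thm:C} below,
shows that the iterates which are not proportional to a given one can be
removed, outside a set whose measure is a negative power of the length of the
average. The second is the case in which all iterates are proportional.

\begin{maintheorem}\label{thm:B}
For every flow $T$, all distinct nonzero reals $a_1,\dots,a_k$ and all bounded
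$h_1,\dots,h_k$, the averages $\frac1N\int_0^N\prod_lh_l(T^{a_lt}x)\,dt$
converge almost everywhere.
\end{maintheorem}

\begin{remark}
Some lower bound on growth is needed in Theorem \ref{thm:A}. If
$\log f\prec\log t$, averages of $h(T^{f(t)}x)$ concentrate on intervals that
are short compared with their distance from the origin, and such moving
averages can diverge \cite{BJR}. Two natural cases are not covered here:
different flows along proportional iterates, and discrete time for functions
that grow faster than $t$.
\end{remark}

Several ingredients are borrowed. Replacing a function by a dual function is
the stashing device of Peluse \cite{Pel}, and Lemma \ref{lem:smooth} is a
smoothing inequality of the kind studied in \cite{Li,CDR}. Absorbing a dual
function from a large scale into the remaining factors is Walsh's reduction
\cite{Walsh}. The use of colors in Sections \ref{sec:sparse} and
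\ref{sec:color} is modelled on the Katz--Trevisan bound for locally decodable
codes \cite{KT}, and the gluing of Cauchy--Schwarz arguments is in the spirit
of Manners \cite{Man}.

\subsection{Outline of the paper}
Section \ref{sec:cor} contains applications. In Section \ref{sec:dec} we prove
the decoupling theorem. Section \ref{sec:pre} collects facts about nilflows and
deduces Theorem \ref{thm:A} from Theorems \ref{thm:B} and \ref{thm:C}. The rest
of the paper proves Theorem \ref{thm:B}. Section \ref{sec:red} reduces it to an
estimate for sparse jumps, and Section \ref{sec:sparse} reduces that estimate
to one for colored jumps, which is proved in Section \ref{sec:color}.

All functions may be taken real valued. We write $\E$ for normalized averages
and expectations, and $Y\ll Z$ for $|Y|\le CZ$.

\section{Corollaries and applications of Theorem \ref{thm:A}}\label{sec:cor}

We begin with a pointwise form of Theorem \ref{thm:BR}. The case $f_i(t)=it$
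gives Furstenberg's averages.

\begin{corollary}
Suppose that $t,f_1,\dots,f_\ell$ are admissible and $f_i\preceq t$. Let
$W\in\mathcal H$ be subpolynomial and tend to $\infty$. Then for every
invertible measure preserving system and all bounded $h_i$, the averages
$\E^W_{n\le N}\prod_ih_i(T^{[f_i(n)]}x)$ converge almost everywhere.
\end{corollary}

\begin{proof}
Since $W'$ is eventually monotone and $tW'\ll W$, summation by parts reduces
the claim to $W(t)=t$. By Boshernitzan's criterion (see \cite[Section 3]{BR}),
either $(f_i(n))$ is uniformly distributed modulo $1$, or $f_i(t)-\alpha t$
converges for some rational $\alpha$. In the second case we may replace $f_i$
by a function $\alpha t+\theta$ that takes no half-integer value on $\Z$,
without changing $[f_i(n)]$ for large $n$. In both cases, for small $\delta$,
the set of $n$ with $f_i(n)$ within $\delta$ of $\frac12+\Z$ has density
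$O(\delta)$.

Consider the flow $S^t(x,r)=(T^{\lfloor r+t\rfloor}x,\{r+t\})$ on
$X\times[0,1)$. Apply Theorem \ref{thm:A} to the functions $h_i(x)$ with
iterates $f_i$, together with $\delta^{-1}1_{[1/2,1/2+\delta)}(r)$ with iterate
$t$. For almost every $x$ the resulting averages converge for some
$r\in(\frac12-\delta,\frac12)$. The extra factor confines $t$ to intervals of
length $\delta$ within $2\delta$ of the integers $n$. There
$\lfloor r+f_i(t)\rfloor=[f_i(n)]$, except for a set of $n$ of density
$O(\delta)$. So the discrete averages eventually oscillate by $O(\delta)$, and
$\delta$ is arbitrary.
\end{proof}

\begin{corollary}
In Theorem \ref{thm:A}, suppose that all $\theta_i$ vanish, and let $A$ be
measurable. For almost every $x\in A$, the set
$\{t>0:T_i^{f_i(t)}x\in A\text{ for all }i\}$ has a density, and this density
is positive.
\end{corollary}

\begin{proof}
Suppose that the density vanishes on a set $B\subset A$ with $\mu(B)>0$. By the
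uniform form of the Furstenberg--Katznelson theorem \cite{FK}, there are $n_0$
and $\delta>0$ such that for every $v\in\R^m$ some $1\le n\le n_0$ satisfies
$\mu(B\cap\bigcap_iT_i^{-L_i(nv)}B)\ge\delta$. The limit of \eqref{eq:model} is
unchanged by $v\mapsto nv$, so for $h_i=1_B$ it has positive integral over $B$.
But it is at most the density in question.
\end{proof}

\section{Decoupling of non-proportional iterates}\label{sec:dec}

For bounded $\Phi:\R\to\R$, $r\ge0$ and
$\bh=(h_{a,0},h_{a,1})_{a\le r}\in[0,H]^{2r}$, put
\[
\partial_\bh\Phi(u)=\prod_{\omega\in\{0,1\}^r}\Phi\Big(u+\sum_ah_{a,\omega_a}\Big),
\qquad
\|\Phi\|_r=\|\Phi\|_{r,H,U}=\big|\E_\bh\E_{u\in[U,2U]}\partial_\bh\Phi(u)\big|^{1/2^r}.
\]
These are seminorms. For $r\ge1$ we have $\E_\bh\partial_\bh\Phi(u)\ge0$ for
each $u$, and for $s\ge1$ we have
$\|\Phi\|_{r+s}^{2^{r+s}}=\E_\bh\|\partial_\bh\Phi\|_s^{2^s}$.

\begin{maintheorem}\label{thm:C}
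Let $\gamma_1,\dots,\gamma_\ell$ belong to a Hardy field, with $\gamma_1(u)=u$
and $\gamma_i(u)/u\to1$. Suppose that for some $\epsilon\in(0,1)$ any two of
them are equal or differ by a function $\succ u^\epsilon$. For Borel functions
$G_i:\R^\ell\to[-1,1]$, with $G_i$ Lipschitz in the $i$th variable, put
\[
\Psi_x(u)=\prod_iG_i(x+\gamma_i(u)e_i),\qquad
\Phi_x(u)=\prod_{i:\,\gamma_i=\gamma_1}G_i(x+ue_i).
\]
For every $r\ge0$ there are $s\ge1$ and $c>0$, and for every $\lambda>0$ there
is $\eta>0$, such that for every $H\ge1$, all large $U$ and every cube $B$ of
side $U/\log U$,
\[
\big|\{x\in B:\ \|\Psi_x\|_r\ge\lambda,\ \|\Phi_x\|_s\le\eta\}\big|\le U^{-c}|B|.
\]
The numbers $s,c,\eta$ do not depend on the $G_i$, and the threshold for $U$
depends on them only through their Lipschitz constants.
\end{maintheorem}

The power saving comes from curvature, through the following lemma.

\begin{lemma}\label{lem:smooth}
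Let $\Lambda^4\le U$ with $\Lambda$ large, and put $T=\Lambda^{1/100}$. Let
$I,I'$ be intervals of length $L\in[U/T,U]$, and let $\delta$ satisfy on $I'-I$
\[
|\delta'|\asymp\Lambda/U,\qquad|\delta''|\ll\Lambda/U^2,\qquad
|(\delta''/\delta')'|\asymp U^{-2}.
\]
Let $w,F,G$ be bounded by $1$, with $G$ Lipschitz, and put
$G^\flat=\E_{h\in[0,T]}G(\cdot+h)$. Then
\[
\E_{y\in I}\E_{\zeta\in I'}\,w(y)F(\zeta)\,(G-G^\flat)\big(\zeta-\delta(\zeta-y)\big)\ll1/T .
\]
\end{lemma}

\begin{proof}
Replacing $G$ by its average over intervals of length $1/T$ turns $G-G^\flat$
into $G*k$, up to $O(1/T)$, where $|\hat k(\xi)|\ll\min(1,T|\xi|,T/|\xi|)$.
Insert an average over translations of $\zeta$ by at most $\Lambda^2$. These
change $\delta$ by $O(1/\Lambda)$, so we may freeze $\delta$ during this
average. For fixed $\zeta$, only the values of $G$ on an interval of length
$O(\Lambda^2)$ then matter. By Plancherel's theorem it suffices to show that
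\[
\E_\zeta\big|\E_yw(y)e^{2\pi i\xi(\zeta)\delta(\zeta-y)}\big|\ll1/T
\]
for every measurable $\xi(\zeta)$ with $T^{-2}\le|\xi(\zeta)|\le T^2$. By
Cauchy--Schwarz in $y$, the square of the left side is at most
$\E_{\zeta,\zeta'}|\E_ye^{2\pi i\varphi(y)}|$, where
$\varphi(y)=\xi\delta(\zeta-y)-\xi'\delta(\zeta'-y)$, $\xi=\xi(\zeta)$ and
$\xi'=\xi(\zeta')$. We may assume $|\zeta-\zeta'|\ge L/T^4$. The function
$q(y)=\delta'(\zeta-y)/\delta'(\zeta'-y)$ is monotone, with
$|(\log q)'|\gg L/(T^4U^2)$. Hence $|1-q\xi/\xi'|\ge T^{-8}$ outside an
interval of length $O(L/T^2)$. Outside that interval
$|\varphi'|\gg\Lambda/(T^{10}U)$ and $|\varphi''|\ll T^2\Lambda/U^2$, and
integration by parts gives a contribution $O(T^{22}/\Lambda)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
We allow indices $i$ with $\gamma_i\ne\gamma_1$ to be omitted from $\Psi_x$,
and induct on the number of such indices that are present. If there are none,
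take $s=\max(r,1)$ and $\eta=\lambda/2$. All terms $o(1)$ below are uniform as
$U\to\infty$.

It suffices to treat $r=0$. Indeed, since $\gamma_i'\to1$, the function
$\partial_\bh\Psi_x$ agrees up to $o(1)$ with the product formed from the
functions $G_i$ differenced in the direction $e_i$. If $\|\Psi_x\|_r\ge\lambda$
and $\|\Phi_x\|_{r+s}$ is small enough, then for a proportion at least
$\lambda^{2^r}/4$ of the $\bh$ we have
$\|\partial_\bh\Psi_x\|_0\ge\lambda^{2^r}/2$ while $\|\partial_\bh\Phi_x\|_s$
is small. Fubini's theorem gives the reduction.

So let $E$ be the exceptional set for $r=0$, suppose that $|E|>U^{-c}|B|$, and
let $x$ be uniformly distributed in $E$. Below,
$\lambda_1,\lambda_2,\ldots>0$ depend only on $\lambda$ and $\ell$.

To \emph{double} a random vector over some data means to take two copies of it
that are conditionally independent given the data. By Cauchy--Schwarz, doubling
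removes a factor bounded by $1$ that depends only on the data, duplicates the
other factors, and squares the lower bound. Call a law on a box \emph{tame} if
its density relative to normalized Lebesgue measure is at most $U^{O(c)}$
outside an event of probability $o(1)$. Doubling divides by a marginal density,
which is at least $U^{-c}$ outside an event of probability $U^{-c}$. Hence
doubling preserves tameness, and conditional laws of a tame law are tame with
probability $1-o(1)$.

\smallskip
\emph{Step 1: the factors proportional to one iterate.}
Fix $j$ with $\gamma_j\ne\gamma_1$, let $J=\{l:\gamma_l=\gamma_j\}$, and write
$y=x_j$. We use the variable $\zeta=\gamma_j(u)+\sum_{l\in J}x_l$ in place of
$u$. Up to $o(1)$, averaging over $u$ amounts to averaging over $\zeta$ in a
fixed interval of length $U$. All factors are Lipschitz in $\zeta$. For
$l\in J$, a function has the form $G(x+\gamma_l(u)e_l)$ exactly when it depends
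only on $\zeta$ and the coordinates other than $x_l$.

Let $R(x,\zeta)$ be the product of all factors except the $j$th, multiplied by
the sign of $\E_u\Psi_x(u)$. Let $D(x,\zeta)$ be the conditional expectation of
$R(x,\zeta)$ given the coordinates other than $y$. Then
$\E\,\E_\zeta DR=\E\,\E_\zeta D^2\ge\lambda^2-o(1)$.

For each $l\in J\setminus\{j\}$ in turn, double over all variables except
$x_l$. This removes the $l$th factor. We get a tame law of $(x,x')$, where
$x'=(x_l')_{l\in J\setminus\{j\}}$. Let $x^\omega$ be $x$ with $x_l$ replaced
by $x'_l$ whenever $\omega_l=1$. Then, with a sign depending on $(x,x')$,
\begin{equation}\label{eq:step1}
\E\,\E_\zeta\pm F(x,x',\zeta)\prod_{a=1}^{n}G^{(a)}\ge\lambda_1,
\qquad F(x,x',\zeta)=\prod_\omega D(x^\omega,\zeta).
\end{equation}
Here $F$ does not depend on $y$, and $G^{(1)},\dots,G^{(n)}$ are the copies of
the factors with $i\notin J$, so that $n\ge1$. Each copy has the form
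$G_i(x^\omega+\gamma^{(a)}(\zeta-y-\beta_a)e_i)$, where $i=i(a)$,
$\gamma^{(a)}=\gamma_i\circ\gamma_j^{-1}$, and $\beta_a$ is a sum of
coordinates indexed by $J\setminus\{j\}$.

\smallskip
\emph{Step 2: the other factors.}
Put $\kappa_a=1/(\gamma^{(a)})'$. The function $\gamma^{(a)}(v)-v$ has index in
$[\epsilon,1]$ and its derivative tends to $0$. So $\kappa_a'$ has an index
$\alpha\in[\epsilon-2,-1]$, and
\begin{equation}\label{eq:curv}
\kappa_a''/\kappa_a'\sim\alpha/v,\qquad(\kappa_a''/\kappa_a')'\sim-\alpha/v^2 .
\end{equation}
Let $\Lambda_1=U^{\epsilon/10}$, $\Lambda_{a+1}=\Lambda_a^{1/1000}$ and
$M_a=\Lambda_a/(U|\kappa_a'(U)|)$. Then $M_a\le U^{1-\epsilon/2}$.

Cut the range of $\zeta$ into pieces of length $U^{1-\epsilon/4}$. For
$|m|\le M_a$, the quantity $\delta_a=m\kappa_a(\zeta-y-\beta_a)$ varies by
$o(1)$ on a piece and its neighbors, so we may freeze it there. The
substitution
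\[
(x_{i(a)},\zeta)\mapsto(x_{i(a)}+m,\ \zeta-\delta_a)
\]
then changes $G^{(a)}$ by $o(1)$, and it moves the piece by a fraction $o(1)$
of its length. The same holds for translates of $G^{(a)}$ by $O(\max_bM_b)$.

For $a=1,\dots,n$ in turn, partition the range of $x_{i(a)}$ into cells of
length about $M_a$ and at most $M_a$. Use the substitution to make all copies
of $G^{(a)}$ independent of the position of $x_{i(a)}$ within its cell. Double
over everything except this position, and record the difference $m_a$ of the
two positions as a new variable. The laws obtained do not depend on the piece.
After summing over the pieces and unfreezing, \eqref{eq:step1} becomes
\begin{equation}\label{eq:step2}
\E\,\E_\zeta\pm\prod_{\tau\in\{0,1\}^n}F_\tau\Big(\zeta-\sum_a\tau_a\delta_a(\zeta-y)\Big)\ge\lambda_2 .
\end{equation}
Here $\delta_a(v)=m_a\kappa_a(v-\beta_a)$ and
$F_\tau=F(x+\sum_a\tau_am_ae_{i(a)},x',\cdot)$. The law of $(x,x',m)$ is tame,
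its $(x,x')$-marginal is unchanged, and the sign does not depend on $\zeta$.

\smallskip
\emph{Step 3: smoothing.}
Condition on all variables except $y$. With probability $1-o(1)$ the
conditional law of $y$ is tame and $|m_a|\ge M_aU^{-O(c)}$ for all $a$. Cut the
ranges of $y$ and $\zeta$ into intervals of length about $U\Lambda_1^{-1/200}$.
On each pair of intervals, $\delta_2,\dots,\delta_n$ are constant up to $o(1)$.
So the product in \eqref{eq:step2} is
$F^0(\zeta)F^1(\zeta-\delta_1(\zeta-y))+o(1)$, where $F^0$ and $F^1$ collect
the factors with $\tau_1=0$ and $\tau_1=1$.

By \eqref{eq:curv}, Lemma \ref{lem:smooth} applies with some
$\Lambda\in[\Lambda_1U^{-O(c)},\Lambda_1]$. If $c$ is small, its saving
outweighs the density of $y$, so we may replace $F^1$ by $(F^1)^\flat$. That
function is almost constant at scale $H$, so we may next replace $F^0$ by
$\E_{h\in[0,H]}F^0(\cdot+h)$. Now bound $(F^1)^\flat$ by $1$ and apply
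Cauchy--Schwarz. This gives an average of expressions of the same form, with
$\delta_1$ removed and with each remaining $F_\tau$ differenced once. Repeating
the argument for $\delta_2,\dots,\delta_n$, we obtain
\[
\E\,\|F(x,x',\cdot)\|_n\ge\lambda_3,
\]
where the seminorm is taken in the variable $\zeta$.

\smallskip
\emph{Step 4: conclusion.}
Write $F=D(x,\zeta)\,g(x,x',\zeta)$. Neither factor depends on $y$. Resample
$y$ from its original conditional law given the other coordinates of $x$,
independently of $x'$. The new law of $(x,x')$ is tame, and $x\in E$. By the
definition of $D$ and the triangle inequality, $\E\|Rg\|_n\ge\lambda_3$.

For fixed $x'$, each factor of $g$ is independent of some $x_l$ with
$l\in J\setminus\{j\}$, so it can be absorbed into $G_l$. Thus $Rg$ is, up to
sign, a product $\Psi'_x$ with the index $j$ omitted and with the same
$\Phi_x$. Returning to the variable $u$ costs $o(1)$. By tameness, for some
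$x'$ the set of $x\in E$ with $\|\Psi_x'\|_n\ge\lambda_3/4$ has measure
$\gg U^{-O(c)}|B|$. Choose $s$ and $\eta$ by the induction hypothesis for $r=n$
and $\lambda_3/4$. For small $c$ we have a contradiction.
\end{proof}

\section{Preliminaries on nilflows and the proof of Theorem \ref{thm:A}}\label{sec:pre}

An $s$-step \emph{nilfunction} on $\R^m$ is a function $v\mapsto F(v\cdot y)$,
where $F$ is continuous on a connected $s$-step nilmanifold $Y$ on which $\R^m$
acts by translations. Passing to the orbit closure, we may assume that the
action is uniquely ergodic. For a flow $T$, the Host--Kra seminorms are
$\hk h_s=\lim_{H\to\infty}(\E_\bh\int\partial_\bh h\,d\mu)^{1/2^s}$, where
$\partial_\bh$ is formed with the translates $T^uh$. We use the following known
facts.
\begin{enumerate}[label=(N\arabic*)]
\item The seminorms increase with $s$, and
$\E_\bh\hk{\partial_\bh h}_k^{2^k}\to\hk h_{k+s}^{2^{k+s}}$ as $H\to\infty$.
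There are factors $Z_s$ such that $\hk h_{s+1}=0$ if and only if
$\E(h|Z_s)=0$. Every $s$-step nilflow factor is contained in $Z_s$, and on
almost every ergodic component $Z_s$ is an inverse limit of $s$-step nilflows
\cite{HK,Zie,Potts}. So by Birkhoff's theorem, for almost every $x$ the
function $u\mapsto\E(h|Z_s)(T^ux)$ can be approximated in Ces\`aro mean by
$s$-step nilfunctions bounded by $\|h\|_\infty$.
\item The averages \eqref{eq:model} converge in $L^2$ \cite{Austin}. If the
$L_i$ are distinct and $|h_i|\le1$, the norm of the limit is at most
$\hk{h_i}_\ell$, computed for $T_i$. This is the usual van der Corput estimate
\cite{HK,Potts}: a factor $j$ with $L_j$ not proportional to $L_i$ is removed
along a direction in $\ker L_j\setminus\ker L_i$.
\item The curve $\mathbf g(t)\cdot y$ is equidistributed in $Y$. This is
\cite[Theorem 4.2]{Ric}, after a substitution $t\mapsto t^{1/d}$ which makes
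all $g_j$ sublinear.
\item For a one-parameter group of translations of $Y$, almost every orbit is
equidistributed in an orbit of the smallest closed connected normal rational
subgroup containing it (see \cite{Lei}). Hence the conditional expectation of a
continuous function on the invariant sets is a continuous function on a
quotient nilmanifold.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm:A} given Theorem \ref{thm:B}]
Each $f_i$ has positive index, so Birkhoff's theorem and a change of variables
show that the averages of $h(T_i^{f_i(t)}x)$ converge almost everywhere to the
invariant conditional expectation of $h$. By approximation we may therefore
assume that $h_i$ is Lipschitz along $T_i$. We may then assume that
$f_i=L_i(\mathbf g)$ and, merging factors, that the $L_i$ are distinct. The
\emph{order} of $i$ is the least $p$ with $L_i(e_p)\ne0$.

Put $s_0=0$. Given $s_{p-1}$, we choose $s_p\ge\max(s_{p-1},\ell)$ large, as
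specified below. For $i$ of order $p$, let $\tilde h_i=\E(h_i|Z_{s_p})$,
computed for $T_i$. For the functions $\tilde h_i$ the theorem follows from
(N1) and (N3), and by (N2) passing to them does not change the limit of
\eqref{eq:model}. Telescoping in increasing order and using (N1) again, it
remains to prove the following claim.

\smallskip
\emph{Claim.} Suppose that some $i_0$ of order $p$ has
$\hk{h_{i_0}}_{s_p+1}=0$. Put
$\Theta_x(v)=\prod h_i(T_i^{L_i(v)}x)$, the product being over the $i$ of order
at least $p$. Then for almost every $x$ and every $s_{p-1}$-step nilfunction
$\psi$, the Ces\`aro averages of $(\psi\Theta_x)(\mathbf g(t))$ tend to $0$.

\smallskip
Let $r=s_{p-1}+1$. Use the variable
$u=L_{i_0}(\mathbf g(t))/L_{i_0}(e_p)$, and for $i$ of order $p$ put
$\gamma_i(u)=L_i(\mathbf g(t))/L_i(e_p)$. These functions satisfy the
hypotheses of Theorem \ref{thm:C}, with $i_0$ in the role of $1$. Let $s$ be
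given by that theorem; we require $s_p\ge s+\ell$. Let $\Psi_x(u)$ be the
product of the factors of order $p$, and $\Phi_x(u)$ the product of those with
$L_i$ proportional to $L_{i_0}$.

Apply Theorem \ref{thm:C} to
$G_i(z)=h_i(\prod_lT_l^{L_l(e_p)z_l}x)$ and integrate in $x$. By the
Borel--Cantelli lemma, for almost every $x$, every rational $\lambda>0$, every
integer $H$ and all large powers $U$ of $2$,
\begin{equation}\label{eq:BC}
\|\Phi_x\|_{s,H,U}\le\eta(\lambda)\quad\Longrightarrow\quad\|\Psi_x\|_{r,H,U}<\lambda .
\end{equation}
The factors of $\Phi_x$ involve a single flow with distinct linear iterates. By
Theorem \ref{thm:B} and Fubini's theorem,
$\Xi_H(x)=\lim_U\|\Phi_x\|_{s,H,U}^{2^s}$ exists almost everywhere. By (N2) and
(N1), $\int\Xi_H\,d\mu\to0$. So $\liminf_H\Xi_H(x)=0$ almost everywhere, and
\eqref{eq:BC} gives
\begin{equation}\label{eq:unif}
\liminf_{H\to\infty}\limsup_{N\to\infty}\frac1N\int_0^N
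\E_\bh\prod_{\omega\in\{0,1\}^r}\Theta_x\Big(\mathbf g(t)+\sum_ah_{a,\omega_a}e_p\Big)\,dt=0 .
\end{equation}
Here we used that the integrand is nonnegative, that factors of order greater
than $p$ are unaffected by the shifts, and that $u$ has positive index.

Fix such an $x$. For a bounded uniformly continuous function on $\R^m$ that
does not depend on $v_1,\dots,v_{q-1}$, translation in the direction $e_q$
changes its averages along $\mathbf g$ by $o(1)$. This follows by changing
variables, because $g_{q+1},\dots,g_m\prec g_q$. Apply this for
$q=1,\dots,p-1$. By (N3), (N4) and the mean ergodic theorem on $Y$, we may
replace $\psi$ at each step by its conditional expectation on the
$e_q$-invariant sets. So we may assume that $e_1,\dots,e_{p-1}$ act trivially
on $Y$.

Now take any limit distribution of the pair consisting of the point
$\mathbf g(t)\cdot y\in Y$ and the Lipschitz function
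$w\mapsto\Theta_x(\mathbf g(t)+we_p)$. It is invariant under the flow in the
direction $e_p$. In this system $\psi$ is measurable with respect to $Z_{r-1}$,
while by \eqref{eq:unif} the function $\Theta_x$ has vanishing $r$th seminorm.
By (N1) they are orthogonal, which proves the claim.
\end{proof}

\section{Reduction of Theorem \ref{thm:B} to sparse jumps}\label{sec:red}

Fix distinct nonzero $a_1,\dots,a_k$ and put $a^*=\max(1,|a_1|,\dots,|a_k|)$.
Fix a Lipschitz function $\phi$ with integral $1$, supported where
$|t|\le1/(32a^*)$. Implied constants may depend on these data. For a dyadic
interval $Q$ and Borel functions $F_l:\R\to[-1,1]$, put
\[
\phi_Q(t)=|Q|^{-1}\phi(t/|Q|),\qquad
A_Q(x)=\int\phi_Q(t)\prod_lF_l(x+a_lt)\,dt .
\]
We allow $k=0$, in which case $A_Q=1$. A point is \emph{central} in $Q$ if it
lies in the middle half of $Q$. We write $\langle\nu\rangle_Q$ for the average
of $\nu$ over $Q$. Throughout, $Q_0$ is a dyadic interval and $K$ is a power of
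$2$, which we may assume to be large.

\begin{definition}
A \emph{layered family} consists of finite collections $\cP_j^+,\cP_j^-$,
$1\le j\le K$, each made of disjoint dyadic subintervals of $Q_0$, with two
properties.
\begin{itemize}
\item Every member of $\cP_j^-$ lies in a member of $\cP_j^+$. These two
collections form \emph{layer} $j$.
\item If an interval $Q$ meets an interval $Q'$ of a later layer, then
$|Q'|\le|Q|/K$.
\end{itemize}
Let $Q_j^\pm(x)$ be the member of $\cP_j^\pm$ containing $x$, and define the
\emph{jump} with \emph{label} $j$ by
$\Delta_j(x)=A_{Q_j^+(x)}(x)-A_{Q_j^-(x)}(x)$. A \emph{selection} consists of
disjoint sets $E_1,\dots,E_K$ such that every $x\in E_j$ is central in both
$Q_j^\pm(x)$. It is \emph{sparse} if $|E_j\cap Q|\le|Q|/K$ for all
$Q\in\cP_j^-$, and hence for all $Q\in\cP_j^+$.
\end{definition}

\begin{theorem}\label{thm:sparse}
There is $c>0$ such that $\sum_j\int_{E_j}|\Delta_j|\ll K^{-c}|Q_0|$ for every
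sparse selection.
\end{theorem}

We deduce Theorem \ref{thm:B} from this by a chaining argument. The exponent
$c\le1$ may decrease from one statement to the next.

\begin{lemma}\label{lem:level}
Consider $n+1\le K^2$ successively finer finite partitions of $Q_0$ into dyadic
intervals. Let $C_t(x)$, $0\le t\le n$, be the cell of $x$ in the $t$th
partition, and let $\hat C_t(x)$ be the largest dyadic subinterval of $C_t(x)$
in which $x$ is central. Let $E_1,\dots,E_n$ be disjoint, with
$C_t\ne C_{t-1}$ on $E_t$ and $|\{x\in E_t:\hat C_t(x)=Q\}|\le|Q|/K$ for all
$t,Q$. Then
\[
\sum_t\int_{E_t}\big|A_{\hat C_t(x)}(x)-A_{\hat C_{t-1}(x)}(x)\big|\,dx\ll(1+n/K)K^{-c}|Q_0|.
\]
\end{lemma}

\begin{proof}
Outside a set of measure $O(|Q_0|/K)$, all ratios $|C_t(x)|/|\hat C_t(x)|$ are
at most $K^3$. Give $x\in E_t$ the label
$j=\#\{t'\le t:C_{t'}(x)\ne C_{t'-1}(x)\}$. Each such change at least halves
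the cell, and the label together with $\hat C_t(x)$ determines $t$. Sort the
points by the ratios at $t-1$ and $t$ and by the residue of $j$ modulo
$4\log_2K+1$, and split the labels of each class into groups of $K$. This gives
$O((1+n/K)\log^3K)$ sparse selections, to which Theorem \ref{thm:sparse}
applies.
\end{proof}

\begin{lemma}\label{lem:chain}
Let $M$ be a power of $2$. For $x\in E\subset Q_0$, let
$Q'(x)\subsetneq Q''(x)$ be dyadic subintervals of $Q_0$, taken from a finite
collection, in both of which $x$ is central. Suppose that
$|\{x\in E:Q'(x)\subset Q\subset Q''(x)\}|\le|Q|/M$ for all dyadic $Q$. Then
$\int_E|A_{Q'(x)}(x)-A_{Q''(x)}(x)|\,dx\ll M^{-c}|Q_0|$.
\end{lemma}

\begin{proof}
Let $\vartheta(Q)$ be the density in $Q$ of the points of $E$ for which $Q$ is
$Q'(x)$ or $Q''(x)$, and put
$\Theta(Q)=\sum_{Q\subset R\subset Q_0}\vartheta(R)$. For real $t\ge0$, let
$C_t(x)$ be the largest dyadic $Q\ni x$ with $\Theta(Q)\ge t$. If there is
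none, take the interval of the smallest length occurring in the collection.
Write $\alpha_t=A_{\hat C_t(x)}(x)$. For $Q^*\in\{Q',Q''\}$, let $t_n^*(x)$ be
$\Theta(Q^*(x))$ rounded down to a multiple of $2^{-n}$. For almost every
$x\in E$ we have $C_{t_n^*}(x)=Q^*(x)$ for all large $n$. With $M=2^{n_0}$, it
therefore suffices to estimate the differences
$\alpha_{t_n^*}-\alpha_{t_{n-1}^*}$ for $n>n_0$, and
$\alpha_{t'_{n_0}}-\alpha_{t''_{n_0}}$.

Fix $n>n_0$. If $t_n^*=t$ and the difference is nonzero, then
$Q^*(x)\subset\hat C_t(x)$, the parent of $Q^*(x)$ has $\Theta\ge t-2^{-n}$,
and $\Theta(Q^*(x))<t+2^{-n}$. Along any chain of dyadic intervals, those with
the last two properties have total $\vartheta$ at most $2^{1-n}$. So the
density hypothesis of Lemma \ref{lem:level} holds with $K=2^{n-1}$. The points
with $\Theta(Q^*(x))>V$ have measure at most $2|Q_0|/V$. Discarding them with
$V=2^{cn/2}$, we get the summable bound $O(2^{-cn/2}|Q_0|)$.

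For the last difference, discard the points with $\Theta(Q'(x))>M^{c/2}$. Split
$[t''_{n_0},t'_{n_0}]$ into dyadic intervals of length at least $1/M$, at most
two of each length. The right endpoint $t$ of each of these satisfies
$\Theta(Q''(x))<t\le\Theta(Q'(x))$, so
$Q'(x)\subset\hat C_t(x)\subset Q''(x)$. Hence $O(\log M)$ applications of
Lemma \ref{lem:level} with $K=M$ finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B} given Theorem \ref{thm:sparse}]
Let $|h_l|\le1$ and
$B_n(\omega)=\int2^{-n}\phi(2^{-n}t)\prod_lh_l(T^{a_lt}\omega)\,dt$. Suppose
that $\limsup B_n-\liminf B_n>\lambda$ on a set of measure greater than
$\lambda$. Choose $M$ disjoint finite intervals of indices $n\ge2$ such that,
in each of them and for all $\omega$ in a set of measure $\lambda/2$, there are
measurably chosen $n'<n''$ with $|B_{n'}(\omega)-B_{n''}(\omega)|>\lambda$.

Take $Q_0$ long and $F_l(x)=h_l(T^x\omega)$. For $x\in Q_0$, use the interval
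of indices numbered $\lfloor Mx\rfloor\bmod M$, and the pair $n',n''$ chosen in
it for $T^x\omega$. Keep $x$ if it is central in its dyadic intervals of
lengths $2^{n'}$ and $2^{n''}$. For fixed $n',n''$ this holds for a quarter of
the values of $\lfloor x\rfloor$, and $T^x\omega$ has law $\mu$ for each $x$.
Lemma \ref{lem:chain} applies for every $\omega$, and integrating in $\omega$
gives $\lambda^2/8\ll M^{-c}$. This is false for large $M$.

So $B_n$ converges almost everywhere. If $\phi$ is supported in $[0,\infty)$,
the limit is the $L^2$-limit of the Ces\`aro averages, whatever $\phi$ is.
Approximating $b^{-1}1_{[0,b]}$ in $L^1$, for $b$ in a countable dense subset
of $[1/(128a^*),1/(64a^*)]$, gives the theorem.
\end{proof}

\section{Sparse jumps}\label{sec:sparse}

We prove Theorem \ref{thm:sparse} by induction on $k$. For $k=0$ all jumps
vanish. Let $c'\le1$ be the exponent for $k-1$ functions. We need the following
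proposition, proved in Section \ref{sec:color}. It handles selections that are
still sparse at one fixed small scale.

\begin{proposition}\label{prop:spread}
There are $c_1,C>0$ with the following property. Let $(E_j)$ be a selection,
let $1/K\le\sigma\le1$, and let $d$ be a dyadic length. Suppose that all
intervals of the layered family have length at least $Kd$, and that
$|E_j\cap I|\le\sigma|I|$ for all $j$ and all dyadic $I$ of length $d$. Then
$\sum_j\int_{E_j}|\Delta_j|\ll(\log K)^C\sigma^{c_1}|Q_0|$.
\end{proposition}

\subsection{Removing one function}

For a function $b$ we have $\int_QbA_Q=\int F_1\,u_{b,Q}$, where for all $x$
and $t$
\begin{equation}\label{eq:dual}
u_{b,Q}(x+a_1t)=\int(b1_Q)(x-a_1m)\,\phi_Q(m+t)\prod_{l\ge2}F_l\big(x+a_lt+(a_l-a_1)m\big)\,dm .
\end{equation}
Note that $|u_{b,Q}|\ll\langle|b|\rangle_Q$. If $b1_Q$ is supported at distance
at least $|Q|/8$ from the complement of $Q$, then $u_{b,Q}$ is supported at
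distance at least $|Q|/16$ from it. Let $\Delta_j^m$ be the jump formed from
the $k-1$ functions $F_l\cdot F_l(\cdot+(a_l-a_1)m)$, $l\ge2$.

\begin{lemma}\label{lem:TT}
Split the labels into blocks of $L$ consecutive labels. Let $b_j$ be supported
on $E_j$, with $\langle|b_j|\rangle_Q\le\beta$ for all $Q$ in layer $j$. Then
$\sum_j\int b_j\Delta_j=\int F_1u$, where $u$ is supported on the intervals
$Q_j^\pm(x)$ with $b_j(x)\ne0$, and
\[
\|u\|_2^2\ll L\beta\sum_j\|b_j\|_1+\sum_j\int|b_j(x)|\sum_{j',Q}
\E_{|m|\le|Q|}|b_{j'}1_Q|(x-a_1m)\,|\Delta_j^m(x)|\,dx .
\]
Here $j'$ runs over the blocks before that of $j$, and $Q$ over the intervals
$Q_{j'}^\pm(x)$.
\end{lemma}

\begin{proof}
Let $u=\sum_ju_j$, where $u_j=\sum_\pm\pm\sum_{Q\in\cP_j^\pm}u_{b_j,Q}$. Pairs
of labels in the same block give the first term, since
$\|u_j\|_1\ll\|b_j\|_1$ and $\|u_{j'}\|_\infty\ll\beta$. For $Q$ in an earlier
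layer $j'$,
\[
\int u_ju_{b_{j'},Q}=\int b_j(x)\int\big(\phi_{Q_j^+(x)}-\phi_{Q_j^-(x)}\big)(t)
\prod_{l\ge2}F_l(x+a_lt)\;u_{b_{j'},Q}(x+a_1t)\,dt\,dx ,
\]
and only $x\in Q$ contribute. Insert \eqref{eq:dual} and replace $\phi_Q(m+t)$
by $\phi_Q(m)$. The inner integral becomes $\Delta_j^m(x)$, with an error
$O(\beta/K)$ for each $j'$.
\end{proof}

\subsection{Thinning}

A sparse selection becomes dense at some smaller scale. The next lemma shows
that, apart from a negligible part, the range of scales in which this happens
is almost impossible to predict from earlier layers.

Let $C_0=\lceil6/c_1\rceil$. Let $\mu$ be a negative power of $2$ with
$\mu\le K^{-\epsilon'}$ for a fixed $\epsilon'>0$, on which constants may
depend. Put $\sigma=\mu^{C_0}$, and assume that $K^{-c'}\le\sigma\mu^6$. Split
the labels into $1/\mu$ equal blocks.

\begin{lemma}\label{lem:thin}
There are sets $\tilde E_j$, collections $\cP_j^*\subset\cP_j^+$, and dyadic
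lengths $\cl(P)\le|P|$ for $P\in\cP_j^*$, such that:
\begin{enumerate}[label=(\alph*)]
\item $\sum_j\int_{E_j\setminus E_j^*}|\Delta_j|\ll\mu^{1/2}|Q_0|$ for some
$E_j^*\subset E_j\cap\tilde E_j$.
\item $\tilde E_j$ is a union of dyadic intervals, each lying in a member of
$\cP_j^-$ and in some $P\in\cP_j^*$, and having length at least $\cl(P)$. Its
density in every interval of layer $j$ is at most $1/(K\sigma)$.
\item If $R$ is an interval from a block before that of $j$, and $d$ is a
dyadic length, then the $P\in\cP_j^*$ with $\cl(P)\le d\le|P|$ cover a
proportion $O_n(K^{-n})$ of $R$, for every $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
The \emph{closing interval} of $x\in E_j$ is the largest dyadic interval $I$
with $x\in I\subset Q_j^-(x)$ and $|E_j\cap I|>\sigma|I|$. It exists for almost
every $x$; let $\cl(x)$ be its length. The closing intervals of $E_j$ are
disjoint, and they cover at most $|E_j\cap Q|/\sigma$ of any $Q$ in layer $j$.
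Put $\theta=\mu^4$. For dyadic $R$ and $d$, let
\[
G(R,d)=\bigcup_j\{x\in E_j:\ Q_j^+(x)\subset R,\ \cl(x)\le d\le|Q_j^+(x)|\}.
\]
For the points of this set with $|Q_j^-(x)|<Kd$, the distinct intervals
$Q_j^-(x)$ are disjoint, so these points have measure at most $|R|/K$. The
other points satisfy the hypothesis of Proposition \ref{prop:spread} with
$2\sigma$. So $G(R,d)$ contributes $O(\mu\theta|R|)$ to the sum of the jumps.
As long as some $G(R,d)$ contains more than $\theta|R|$ of the remaining
points, remove them. This costs $O(\mu|Q_0|)$ in total, and the remaining set
$E'$ satisfies
\begin{equation}\label{eq:pierce}
|E'\cap G(R,d)|\le\theta|R|\qquad\text{for all }R,d .
\end{equation}

For $Q$ in layer $j$ with $|Q|\ge d$, let $\alpha_d(Q)$ be the density in $Q$
of $\{y\in E'\cap E_j:\cl(y)\le d\}$. Put $\alpha_d(Q)=0$ if $|Q|<d$. Then
$\sum_{Q\subset R}\alpha_d(Q)|Q|\le3\theta|R|$. Indeed, \eqref{eq:pierce}
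covers the points with $Q_j^+(y)\subset R$. The remaining points have a single
label, so they have measure at most $|R|/K$. Expanding the $n$th power and
ordering the intervals by inclusion gives
\begin{equation}\label{eq:JN}
\int_R\Big(\sum_{Q\subset R}\alpha_d(Q)1_Q\Big)^n\le n!\,(3\theta)^n|R| .
\end{equation}
For $P\in\cP_j^+$ and $d\le|P|$, let $\Theta_d(P)$ be the sum of $\alpha_d(Q)$
over the $Q\supset P$ in earlier layers of the block of $j$. It increases with
$d$. Let $\cl(P)$ be the least $d\le|P|$ with $\Theta_d(P)>\mu^2$, and let
$\cP_j^*$ consist of the $P$ for which there is one. Let $E_j^*$ be the set of
$x\in E'\cap E_j$ with $Q_j^+(x)\in\cP_j^*$ and $\cl(x)\ge\cl(Q_j^+(x))$, and
let $\tilde E_j$ be the union of their closing intervals. Then (b) is clear,
and (c) follows from \eqref{eq:JN}.

For (a), let $E''$ consist of the points of $E'$ in one block that lie in no
$E_j^*$. Apply Lemma \ref{lem:TT} to this block with $L=1$, $\beta=1/K$ and
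$b_j=1_{E''\cap E_j}\operatorname{sign}\Delta_j$. Split the second term
according to the value of $\cl(y)$, where $y=x-a_1m$.
\begin{itemize}
\item The terms with $\cl(y)\le\cl(x)$ contribute $O(\mu^2|E''|)$, because
$\Theta_{\cl(x)}(Q_j^+(x))\le\mu^2$.
\item If $\cl(x)<\cl(y)\le|Q_j^+(x)|$, then $x\in G(Q,\cl(y))$. Fixing $y$ and
using \eqref{eq:pierce}, these terms contribute $O(\theta|E''|)$.
\item If $\cl(y)>|Q_j^+(x)|$, fix $Q$, $m$ and the closing interval $I$ of $y$.
Then $Q_j^+(x)$ lies in one of two dyadic intervals of length $|I|$ that cover
$I+a_1m$. By the induction hypothesis the integral over $x$ is
$O(K^{-c'}|I|)$. Summing over $I$ and $Q$, these terms contribute
$O(K^{-c'}\sigma^{-1}|E'''|)$, where $E'''$ is the union of the $E_j$ in the
block.
\end{itemize}
So the sum of $\|u\|_2^2$ over all blocks is $O(\mu^2|Q_0|)$. Each block
contributes at most $|Q_0|^{1/2}\|u\|_2$, and Cauchy--Schwarz over the $1/\mu$
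blocks gives (a).
\end{proof}

\subsection{Stability of weights}

Let $\E_d$ denote averaging over the dyadic intervals of length $d$.

\begin{lemma}\label{lem:stable}
Let $\cP$ be a finite family of disjoint dyadic subintervals of a dyadic
interval $R$, with dyadic lengths $\cl(P)\le|P|$. Suppose that for each $d$ the
$P$ with $\cl(P)\le d\le|P|$ cover at most $\delta|R|$. Let $m_1,\dots,m_r$ be
independent, with $m_i$ uniform on $[-M_i,M_i]$ and $M_i\ge|R|$, and for
arbitrary measurable sets $S_\omega$ put
\[
\pi_m(x)=\prod_{\omega\in\{0,1\}^r\setminus\{0\}}1_{S_\omega}\Big(x-\sum_i\omega_ia_im_i\Big).
\]
Then
$\E_m\sum_P\int_P|\E_{\cl(P)}\pi_m-\langle\pi_m\rangle_P|\ll\delta^{1/(3r+6)}|R|$.
\end{lemma}

\begin{proof}
Let $n$ be a power of $2$ with $n\asymp\delta^{-1/(r+2)}$. Discard the $P$ with
$|P|>|R|/n$, which cover $O(\delta|R|\log n)$. Let $\E_d^h$ denote averaging
over the dyadic intervals translated by $h$. For $x\in P$, call
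$[\cl(P)/n,\,n|P|]$ the \emph{range} of $x$, and put
\[
\xi(x,m,h)=\big|\E^h_{\cl(P)/n}\pi_m(x)-\E^h_{n|P|}\pi_m(x)\big| .
\]
Put $\xi=0$ outside the intervals $P$. For $h$ uniform modulo $|R|$, with
probability $1-O(1/n)$ the interval $P$ lies in a single translated interval of
length $n|P|$. In that case its term in the lemma is at most
$2\int_P\xi+O(|P|/n)$. So it suffices to bound the mean of $\xi$ over $x\in R$,
$m$ and $h$.

Choose $h$ as above. Choose $w$ uniformly in a union of a fixed number of
translated intervals of length $|R|$ that covers the $ra^*|R|$-neighborhood of
$R$. Independently choose $m_i^0\in[-2M_i,2M_i]$ and $y_{i,e}\in[0,|R|]$
uniformly, for $i\le r$ and $e\le n$. For $s\in\{1,\dots,n\}^r$ put
\[
x_s=w+\sum_ia_iy_{i,s_i},\qquad m_s=(m_i^0+y_{i,s_i})_i,\qquad h_s=h+\sum_ia_iy_{i,s_i}.
\]
The law of $(x_s,m_s,h_s)$ dominates a constant multiple of the law of
$(x,m,h)$. The factor of $\pi_{m_s}(x_s)$ indexed by $\omega$ does not depend
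on the $s_i$ with $\omega_i=1$. So, as functions of $w$, all the
$\pi_{m_s}(x_s)$ are determined by one vector $Y(w)$ of at most $2^rn^{r-1}$
bits.

The laws of $Y$ on the translated intervals containing $w$ form a martingale.
Stop it each time it has moved by more than $\eta/2$ in total variation since
the previous stop. By the chain rule for entropy and Pinsker's inequality, the
expected number of stops is $O(n^{r-1}/\eta^2)$. If $\xi(x_s,m_s,h_s)>\eta$,
there is a stop in the range of $x_s$.

Two ranges overlap only if one contains the upper end of the other. For
$s'\ne s$, the point $x_{s'}$ involves a variable $y_{i,e}$ that is independent
of $x_s$. So the ranges of $x_s$ and $x_{s'}$ overlap with probability
$O(\delta\log n)$. Therefore
\[
\E\,\E_s\,\xi(x_s,m_s,h_s)\ll\eta+\frac1{n\eta^2}+n^r\delta\log n .
\]
Take $\eta=n^{-1/3}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sparse} given Proposition \ref{prop:spread}]
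Put $\mu_1=2^{-\lfloor\epsilon\log_2K\rfloor}$, $\sigma_i=\mu_i^{C_0}$,
$\mu_{i+1}=\sigma_i^2$ and $\sigma_0=1$. Choose $\epsilon>0$ so small that
Lemma \ref{lem:thin} applies to $\mu_1,\dots,\mu_k$, and call the blocks for
$\mu_i$ the $i$-\emph{blocks}. At a cost $O(\mu_1^{1/2}|Q_0|)$, replace $E_j$
by the intersection of the $k$ sets $E_j^*$.

For $i=1,\dots,k+1$ we construct a random weight $\nu\ge0$, a random set
$\mathcal J$ of labels and random functions $F_i,\dots,F_k$. We put
\[
\mathcal L_i=|Q_0|^{-1}\,\E\sum_{j\in\mathcal J}\int_{E_j}\nu\,|\Delta_j| ,
\]
where $\Delta_j$ is formed from these functions. Thus $\mathcal L_{k+1}=0$. For
$i=1$ take $\nu=1$, all labels, and the given functions.

Given $\nu$, let $\iota(Q)$ be the least integer $\iota\ge0$ such that
$\langle\nu\rangle_R\le2^\iota$ for all dyadic $R$ with
$Q\subset R\subset Q_0$. To pass from $i$ to $i+1$, choose uniformly a label
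$j'$, a sign $\pm$, and numbers $m(Q)\in[-|Q|,|Q|]$ for $Q\in\cP_{j'}^\pm$. On
each such $Q$ put
\[
\nu'(x)=K2^{-\iota(Q)}\nu(x)\,(\nu1_{E_{j'}\cap Q})(x-a_im(Q)),\qquad
F_l'(x)=F_l(x)F_l\big(x+(a_l-a_i)m(Q)\big),
\]
and let these functions vanish elsewhere. If $j'\in\mathcal J$, let
$\mathcal J'$ consist of the labels in the $i$-blocks after that of $j'$.
Otherwise let it be empty. Since $\langle\nu\rangle_Q\le2^{\iota(Q)}$, we have
$\E\int\nu'\ll\E\int\nu$. So $\E\int\nu\ll|Q_0|$ and $\nu\le K^{2^i}$ at every
stage.

We claim that at stage $i\le k$, with $\rho=1/(K\sigma_{i-1})$,
\begin{equation}\label{eq:rel}
\E\sum_{j\in\mathcal J}\ \sum_{Q\text{ in layer }j}
\Big(\int_{E_j\cap Q}\nu-\rho\int_Q\nu\Big)_+\ll|Q_0|/K .
\end{equation}
For $i=1$ the left side is zero. For $i>1$, let $R$ be an interval of the
collection chosen last. By induction, on $R$ the weight $\nu$ is a constant,
at most $K^{2^i}$, times a product $\pi_m$ as in Lemma \ref{lem:stable} with
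$r=i-1$. The sets $S_\omega$ do not depend on $m$. By Lemma
\ref{lem:thin}(b) for $\mu_{i-1}$, the terms of \eqref{eq:rel} inside a given
$P\in\cP_j^*$ add up to at most
$3K^{2^i}\int_P|\E_{\cl(P)}\pi_m-\langle\pi_m\rangle_P|$. Now \eqref{eq:rel}
follows from Lemma \ref{lem:thin}(c), with $n$ large, and Lemma
\ref{lem:stable}.

By \eqref{eq:rel}, at a cost $O(1/K)$ we may keep only those $x\in E_j$ for
which both intervals $Q=Q_j^\pm(x)$ satisfy
$\int_{E_j\cap Q}\nu\le2\rho\int_Q\nu$. Since $\iota$ is monotone and takes
$O(\log K)$ values, each point lies in $O(\log K)$ intervals of the collections
$\cP_j^-$ on which $\iota$ differs from its value on the enclosing member of
$\cP_j^+$. So at a further cost $O(\rho\log K)$ we may assume that
$\iota(Q_j^+(x))=\iota(Q_j^-(x))$.

For each common value $\iota$, apply Lemma \ref{lem:TT} with $L=K\mu_i$,
$\beta=2\rho$, and $b_j$ equal to $2^{-\iota}\nu\operatorname{sign}\Delta_j$ on
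the corresponding points. The resulting function $u_\iota$ is supported on a
set of measure $O(2^{-\iota}(|Q_0|+\int\nu))$. Also $L\rho\le\mu_1$, and
$\E\sum_\iota2^\iota\|u_\iota\|_2^2\ll(\mu_1+\mathcal L_{i+1})|Q_0|$ by the
construction of $\nu'$. Cauchy--Schwarz gives
\[
\mathcal L_i\ll\mu_1+\big((\mu_1+\mathcal L_{i+1})\log K\big)^{1/2}.
\]
Iterating, $\mathcal L_1\ll\mu_1^{1/2^k}\log K$, which proves the theorem.
\end{proof}

\section{Colored jumps}\label{sec:color}

It remains to prove Proposition \ref{prop:spread}. We consider many small
translates of a point at once, indexed by \emph{colors}, and show that they
cannot all jump at different labels. The induction on the number of functions
requires a more general class of families.

Let $\cC=\{0,1/a_1,\dots,1/a_k\}$ and $b=k+1$. Let $\cR=\cC^n$ be the set of
words of length $n$. A \emph{node} of depth $i$ is the set of words with a
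given prefix of length $i$. A \emph{profile} is a map
$\gamma:\cR\to\cC\cup\{*\}$. It \emph{decides} a node if it is constant on that
node with a value in $\cC$. Let $\beta_t(i)$ be the probability of fewer than
$t$ successes in $i$ independent trials with success probability $1/b$. Then
$\beta_t(i)\to0$ as $i\to\infty$, and
\begin{equation}\label{eq:binom}
\beta_{t+1}(i+1)=(1-1/b)\beta_{t+1}(i)+\beta_t(i)/b,\qquad\beta_{t+1}(0)=1 .
\end{equation}
A profile is $(t,D)$-\emph{regular} if for every $i\le D$ it leaves at most a
proportion $\beta_t(i)$ of the nodes of depth $i$ undecided.

Fix an integer $P\ge2$ and reals $d_r$, $r\in\cR$. The colors are the elements
$s$ of $\{1,\dots,P\}^\cR$, and $N$ is their number. We call $F_l(z,s)$
$(t,D)$-regular if it is a finite product of functions bounded by $1$, each of
the form
\[
\varphi\Big(z+a_l\sum_{\gamma(r)\ne*}\gamma(r)s_rd_r,\ (s_r)_{\gamma(r)=*}\Big)
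\]
for a $(t,D)$-regular profile $\gamma$. Let $\Delta_j(x,s)$ be the jump formed
from the functions $F_l(\cdot,s)$. An \emph{assignment} gives, for each $x$,
distinct labels $j(x,s)$ to some of the colors, in such a way that $x$ is at
distance at least $|Q|/8$ from the complement of $Q=Q^\pm_{j(x,s)}(x)$. Colors
without a label contribute zero below.

\begin{theorem}\label{thm:color}
Consider any $k'\le k$ of the slopes $a_l$, and let $t\ge0$. There are $D,c,C$,
depending only on $b,k',t$, with the following property. Suppose that $n\ge D$,
$N\le K$, the $F_l$ are $(t,D)$-regular, and all intervals of the layered
family have length at least $K^{1/2}P\sum_r|d_r|$. If $\kappa\ge\log K$,
$0\le\nu\le e^\kappa$ and $\langle\nu\rangle_{Q_0}\le1$, then for every
assignment
\[
\int_{Q_0}\nu(x)\,\E_s|\Delta_{j(x,s)}(x,s)|\,dx\ll\kappa^CN^{-c}|Q_0| .
\]
The implied constant may depend on $n$.
\end{theorem}

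\begin{proof}[Proof of Proposition \ref{prop:spread} given Theorem \ref{thm:color}]
Take $k'=k$, $t=0$ and $n=D$. We may assume that $\sigma$ is small. Choose $P$
with $N\le\sigma^{-1/3}\ll N$. Number the words by $r=0,1,\dots$, let $h$ be
uniform in $[0,d]$, and put $d_r=hP^r$ and $x_s=x+\sum_rs_rd_r$. The functions
$F_l(z+\sum_rs_rd_r)$ are regular, with the constant profiles $1/a_l$. Put
$j(x,s)=j$ if $x_s\in E_j$ and no other $x_{s'}$ lies in $E_j$. Then
$\Delta_j(x,s)=\Delta_j(x_s)$. Given $x_s$, each other $x_{s'}$ is uniform on
an interval of length at least $d$, so it lies in $E_j$ with probability at
most $3\sigma$. Applying Theorem \ref{thm:color} with $\nu=1$ and averaging
over $h$ gives the bound $O((N\sigma+(\log K)^CN^{-c})|Q_0|)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:color}]
We induct on $k'$; the case $k'=0$ is trivial. Number the slopes in use so that
the first is $a_1$. Let $D',c',C'$ be given for $k'-1$ and $t+1$. Choose
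$D\ge D'$ such that
\[
\alpha:=\beta_{t+1}(D)\le\min\big(\tfrac12,\ c'/(2C')\big).
\]
Exponents written $O(1)$ depend only on $b$ and $D$.

\smallskip
\emph{Step 1: normalizing the weight.}
Define $\iota(Q)$ as in Section \ref{sec:sparse}. For each $x$, only
$O(\kappa)$ colors have different values of $\iota$ on their two intervals, and
we discard them. For each value $\iota$, the maximal dyadic intervals $R$ with
$\iota(R)=\iota$ satisfy $\sum_R2^\iota|R|\le2|Q_0|$. Treating each $R$
separately with the weight $2^{-\iota}\nu$, and losing a factor $O(\kappa)$, we
may assume that $\langle\nu\rangle_Q\le1$ for every interval $Q$ in use.

Put
\[
W_j(z,s)=\sum_\pm\big\langle\nu1_{\{j(\cdot,s)=j\}}\big\rangle_{Q_j^\pm(z)},
\]
a term being zero if the interval does not exist. Labels are distinct, so
\begin{equation}\label{eq:W}
\sum_sW_j(z,s)\le2 .
\end{equation}
Also $\int\sum_jW_j(\cdot,s)\le2|Q_0|$. Let $\Lambda\ge2$, and discard $(x,s)$
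if $\sum_{j\le j(x,s)}W_j(x,s)>\Lambda$. This sum is constant on
$Q^-_{j(x,s)}(x)$, where $\nu$ has average at most $1$. So the cost is
$O(|Q_0|/\Lambda)$. Afterwards, recomputing the $W_j$, we have
$\sum_jW_j\le\Lambda+2$ everywhere. Let $\mathcal O|Q_0|$ be what remains of
the integral.

\smallskip
\emph{Step 2: a linear model.}
Let $u_j(\cdot,s)$ be formed as in the proof of Lemma \ref{lem:TT} from
$b_j=\nu1_{\{j(\cdot,s)=j\}}\operatorname{sign}\Delta_j(\cdot,s)$. Take a prime
$p$ with $4P<p\le8P$, and let
$\mathsf V=\F_p^\cR\times\F_p^{\cR\times\cC}$. Its elements are written
$v=(s,\tau)$, and $s$ is called the color of $v$. The \emph{box} consists of
the $v$ with all coordinates in $\{1,\dots,P\}$. For $v$ in the box put
\[
\langle\tau\rangle=\sum_{r,c}c\,\tau_{r,c}d_r,\qquad
U_j(z,v)=u_j(z+a_1\langle\tau\rangle,s),
\]
and put $U_j=0$ off the box. The shifts are much shorter than the intervals, so
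$|U_j(z,v)|\ll W_j(z,s)$.

A \emph{direction} is a $(t,D)$-regular profile that is constant on each node
of depth $D$. There are $O(1)$ directions, and each has $\gamma\ne*$ on at
least half of $\cR$. Let $\mathsf H_\gamma\subset\mathsf V$ be spanned by the
vectors $(e_r,-e_{r,\gamma(r)})$ with $\gamma(r)\ne*$. Every regular profile
becomes a direction when we set it equal to $*$ on its undecided nodes of depth
$D$. Hence on the box
$F_1(z+a_1\langle\tau\rangle,s)=\prod_\gamma\varphi_\gamma(z,v)$, where
$|\varphi_\gamma|\le1$ and $\varphi_\gamma$ depends only on $z$ and
$v+\mathsf H_\gamma$. Translating $z$ and averaging over $\tau$, we get
\begin{equation}\label{eq:start}
\mathcal O\ll\Big|\E_{z\in Q_0}\E_{v\in\mathsf V}\prod_\gamma\varphi_\gamma(z,v)\sum_jU_j(z,v)\Big| .
\end{equation}

\smallskip
\emph{Step 3: doubling.}
A \emph{configuration} is a subspace $\mathsf C$ of a power of $\mathsf V$. Its
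coordinates are called vertices. Some vertices are \emph{live}, and one live
vertex $\mathsf t$ is the \emph{target}. A \emph{form} on $\mathsf C$ is a
function
\[
\mathcal U(z,v)=\sum_{\mathbf j}c(z,v,\mathbf j)\prod_{L\text{ live}}U_{j_L}(z,v_L).
\]
The sum is over labels with $j_L<j_{\mathsf t}$ for all $L\ne\mathsf t$. We
require that $|c|\ll\Lambda^{O(1)}$ and that $c(\cdot,v,\mathbf j)$ is constant
on each interval of layer $j_{\mathsf t}$ or later.

Let $\pi$ be a linear map on $\mathsf C$, and let
$\mathsf C'=\{(v,v'):\pi v=\pi v'\}$. Suppose that the color of the target
takes at least $N^{1/2}$ values on $\ker\pi$. By \eqref{eq:W}, in a product of
two copies of a form, the terms in which the two targets have the same label
contribute $O(\Lambda^{O(1)}N^{-1/2})$ to the mean over $\mathsf C'$. The other
terms fall into two halves, which are exchanged by swapping the copies. Each
half is a form whose target is the one with the later label. We use this in two
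ways.

First, for each direction $\gamma$ in turn, apply Cauchy--Schwarz with
$\pi(v)=(v_L+\mathsf H_\gamma)_L$. This removes all copies of $\varphi_\gamma$.
The kernel contains the constant elements of $\mathsf H_\gamma$, so the
condition on $\pi$ holds. We arrive at a form on the \emph{cube}. Its vertices
are the subsets of the set of directions, all of them live, and the only
constraints are that $v_L-v_{L'}\in\mathsf H_\gamma$ when $L$ and $L'$ differ
just in $\gamma$.

Second, let $V\ne\mathsf t$ be live, and take $\pi(v)=v_V$. Write the mean of
the form as $\E_z\E_{v_V}\sum_jU_j(z,v_V)\mathcal D_j(z,v_V)$. Its square is
\[
\ll\Lambda\,\E_z\E_{v_V}\sum_jW_j(z,s_V)\,\mathcal D_j(z,v_V)^2 .
\]
The factor $W_j$ is constant on the intervals of later layers, so the sum over
$j$ can be absorbed into $c$. The new configuration consists of two copies of
the old one glued at $V$, which is no longer live. Thus all our configurations
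are trees of cubes, in which every live vertex lies in exactly one cube.

The condition on $\pi$ holds here as well. The path from $\mathsf t$ to $V$
leaves the cube of $\mathsf t$ at a vertex that differs from $\mathsf t$ in
some direction $\gamma$. Put any element of $\mathsf H_\gamma$ on the
corresponding half of that cube containing $\mathsf t$, and on everything
attached to this half, and put $0$ elsewhere. This gives an element of
$\ker\pi$.

The \emph{distance} of a vertex is the number of cubes on its path from
$\mathsf t$. Gluing at $V$ creates only vertices of greater distance than $V$.
So by always gluing at a live vertex $V\ne\mathsf t$ of least distance, we
reach, after $e=O(1)$ doublings in all, a configuration in which every live
vertex other than $\mathsf t$ has distance at least $D$. It carries a form with
\begin{equation}\label{eq:doubled}
\mathcal O^{2^e}\ll\Lambda^{O(1)}\big(|\E_z\E_{v\in\mathsf C}\,\mathcal U|+N^{-1/2}\big).
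\end{equation}

\smallskip
\emph{Step 4: a parametrization.}
We attach a profile $\gamma_L$ to every vertex, starting with
$\gamma_{\mathsf t}\equiv*$. Consider a cube whose vertex nearest to the target
is $L_0$, at distance $i$. If $i\ge D$, give all its vertices the profile of
$L_0$. If $i<D$, let $L$ differ from $L_0$ in the set $\Gamma$ of directions.
Then $\gamma_L$ agrees with $\gamma_{L_0}$, with one exception. If
$\gamma_{L_0}(r)=*$, and some $\gamma\in\Gamma$ decides the depth $i$ node of
$r$ with value equal to the $(i+1)$th letter of $r$, then $\gamma_L(r)$ is that
letter.

At distance $i\le D$ the profiles are constant on nodes of depth $i$. Let
$\alpha_i$ be the density of $\{\gamma_{L_0}=*\}$. Any single direction in
$\Gamma$ decides all but a proportion $\beta_t(i)$ of the nodes of depth $i$.
So for $L\ne L_0$, the density of $\{\gamma_L=*\}$ is at most
$\alpha_i-(\alpha_i-\beta_t(i))/b$. By \eqref{eq:binom}, the profile of every
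live $L\ne\mathsf t$ is $(t+1,D)$-regular, and $A_L=\{\gamma_L=*\}$ has density
at most $\alpha$.

For $s\in\F_p^\cR$ define
\[
\varsigma(s)_L=\sum_{\gamma_L(r)=*}s_r(e_r,0)+\sum_{\gamma_L(r)\ne*}s_r(0,e_{r,\gamma_L(r)}).
\]
Along an edge in direction $\gamma$, the two profiles differ only at words $r$
where one equals $*$ and the other equals $\gamma(r)$. Hence
$\varsigma(s)\in\mathsf C$. So every element of $\mathsf C$ is uniquely of the
form $v^0+\varsigma(s)$, where the target of $v^0$ has color $0$.

\smallskip
\emph{Step 5: removing the first function.}
Fix $v^0$, with target $(0,\tau^0)$. Only terms with all live vertices in the
box matter. The color $s_L$ of a live $L\ne\mathsf t$ depends only on
$s|_{A_L}$. Since $p>4P$, there is no wrapping around, and
\[
\langle\tau_L\rangle-\langle\tau^0\rangle=\delta_L(s):=\delta_L^0+\sum_{r\notin A_L}\gamma_L(r)s_rd_r
\]
for a constant $\delta_L^0$. Call the pairs $g=(L,s|_{A_L})$ \emph{generators}.
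There are $O(N^\alpha)$ of them.

Expand the target factor, writing $z+a_1\langle\tau^0\rangle=x+a_1t'$, where
$t'$ is the time variable of the jump at $x$. Then $z$ lies in
$Q^+_{j(x,s)}(x)$, so the coefficient $c$ does not depend on $t'$. By
\eqref{eq:dual}, the factor of $L$ is a sum, over the intervals
$Q=Q_{j_L}^\pm(x)$, of integrals in $m$ of
\[
\pm\nu(y)\,1_{\{y\in Q,\ j(y,s_L)=j_L\}}\,\phi_Q(m+t'+\delta_L)
\prod_{l\ge2}F_l\big(x+a_l(t'+\delta_L)+(a_l-a_1)m,\ s_L\big),
\]
where $y=x-a_1m$. Replacing $\phi_Q(m+t'+\delta_L)$ by $\phi_Q(m)$ costs
$O(\Lambda^{O(1)}/K)$ in total. The integral over $t'$ then becomes a jump of
$k'-1$ functions.

To apply the induction hypothesis, choose independently for each generator $g$
a uniform label $j_g$, a uniform sign, and uniform numbers
$m_g(Q)\in[-|Q|,|Q|]$ for $Q\in\cP_{j_g}^\pm$. Regard $m_g$ as a function on
$\R$ that is constant on these intervals and zero elsewhere. For $x$ in such an
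interval $Q$ and $y=x-a_1m_g(x)$, put
\[
\varrho_g(x)=K\nu(y)1_{\{y\in Q,\ j(y,s_L)=j_g\}},
\]
and put $\varrho_g=0$ elsewhere. Then $\varrho_g\le Ke^\kappa$ and
$\E\varrho_g(x)\ll\Lambda$. So $\varrho_g\ll\Lambda\tilde\varrho_g$, where
$\tilde\varrho_g\ge0$ depends only on $x$ and the choices for $g$, and
satisfies $\E\tilde\varrho_g(x)=1$ and $\tilde\varrho_g\ll Ke^\kappa$.

Define
\[
F_l'(z,s)=F_l(z,s)\prod_LF_l\big(z_L+(a_l-a_1)m_g(z_L),\ s_L\big),
\qquad z_L=z+a_l\delta_L(s),\quad g=(L,s|_{A_L}),
\]
omitting the factors for which $s_L$ is not a color. The factor indexed by $L$
has profile $\gamma_L$, so $F_l'$ is $(t+1,D')$-regular. In the terms that
occur, $z_L$ lies in $Q_{j(x,s)}^+(x)$, where $m_g$ is constant. For fixed $s$,
the jump $\Delta'$ formed from the $F_l'$ involves only the generators
$(L,s|_{A_L})$, and each other $\tilde\varrho_g$ has mean $1$. Hence, with
$\nu'=\nu\prod_g\tilde\varrho_g$,
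\[
|\E_z\E_{s\in\F_p^\cR}\mathcal U|\ll\Lambda^{O(1)}\Big(\frac1K+
\frac1{|Q_0|}\,\E\int\nu'(x)\,\E_s|\Delta'_{j(x,s)}(x,s)|\,dx\Big).
\]
Now $\E\nu'=\nu$ and $\nu'\le e^{\kappa'}$, where $\kappa'\ll N^\alpha\kappa$.
Apply the induction hypothesis to $\nu'/(1+\langle\nu'\rangle_{Q_0})$. The last
term is
\[
\ll(N^\alpha\kappa)^{C'}N^{-c'}\le\kappa^{C'}N^{-c'/2}.
\]
By \eqref{eq:doubled},
$\mathcal O^{2^e}\ll\Lambda^{O(1)}\kappa^{C'}(N^{-c'/2}+N^{-1/2})$. Take
$\Lambda$ to be a small power of $N$, with exponent depending only on $b$, $D$
and $c'$. This closes the induction.
\end{proof}

This completes the proofs of Proposition \ref{prop:spread}, Theorem
\ref{thm:sparse}, Theorem \ref{thm:B} and Theorem \ref{thm:A}.

\end{document}
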